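\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\pf}{\noindent {\bf Proof of the lemma.}\ }
\newcommand{\done}{\hfill $\blacksquare$\bigskip}

\title{The sharp range for $h$-fold sums from a set with few products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

We first fix some notation. For a finite set $A$ of complex numbers, $A.A$
is the set of products of two elements of $A$, $hA$ is the set of sums of
$h$ elements, and $A^{(k)}$ is the set of products of $k$ elements, with
repetitions allowed. Implied constants are absolute unless they carry a
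subscript.
\bigskip

Since the work of Erd\H os and Szemer\'edi \cite{es} it has been known that
a set with few products must have many sums. For a set $A$ of $n$ integers,
the work of Chang \cite{chang1} and of Bourgain and Chang \cite{bc} gives two
strong forms of this principle. First, if $|A.A| \leq n^{1+\eps}$ then
$|hA| \gg_{h,\eps} n^{h-\delta}$, where $\delta \to 0$ as $\eps \to 0$.
Second, $\max(|kA|,|A^{(k)}|) \geq n^{b(k)}$, where $b(k) \to \infty$.
P\'alv\"olgyi and Zhelezov \cite{pz} later showed that one can take
$b(k) \gg \log k/\log\log k$. These proofs use prime factorization.

Croot and Hart \cite{ch} asked for the same two results over $\R$ and $\C$.
For real sets with $|A.A| \leq n^{1+\eps}$, where $\eps$ is small in terms of
$h$, they proved
$$
|hA|\ \geq\ n^{\log(h/2)/(2\log 2) + 1/2 - f_h(\eps)},
\qquad f_h(\eps) \to 0 \ {\rm as}\ \eps \to 0.
$$
Konyagin \cite{konyagin} obtained an exponent of order $\log h$ for complex
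sets with $\eps$ of order $1/h$. Bush and Croot \cite{bush} raised the
exponent for real sets to $\exp(c\sqrt{\log h})$.

The strongest results so far combine two deep theorems. One is the weak
polynomial Freiman-Ruzsa conjecture, proved by Gowers, Green, Manners and Tao
\cite{ggmt}. The other is the bound for linear equations in multiplicative
groups that comes from the subspace theorem \cite{ess,av}. This approach is
due to Chang \cite{chang2} and Mudgal \cite{mudgal}; see also Harrison,
Mudgal and Schmidt \cite{hms}. For $A \subseteq \C$ with $|A.A| \leq Kn$ it
gives
$$
|hA|\ \gg_h\ n^h/K^{O_h(1)}.
$$
With the bound of Amoroso and Viada \cite{av}, the exponent of $K$ has order
$h^5 \log h$, so for $K = n^\eps$ one needs $\eps$ to lie below a negative
power of $h$. The same approach gives $b(k) \geq (\log k)^c$ over $\R$, as
recorded in \cite{bssz}.

In the other direction, Bloom, Sawin, Schildkraut and Zhelezov \cite{bssz}
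recently constructed arbitrarily large sets $A \subseteq \R$ with
\begin{equation} \label{bssz_bound}
\max(|kA|,|A^{(k)}|)\ \leq\ |A|^{O(\log k/\log\log k)},
\end{equation}
and suggested that this exponent is best possible.

In this paper we prove both results over $\C$ with the optimal dependence on
the number of summands, up to absolute constants.

\begin{theorem} \label{main1}
There is an absolute constant $C$ such that the following holds for all
$h \geq 2$ and $n \geq 1$. If $A$ is a set of $n$ complex numbers and
$|A.A| \leq Kn$, then
$$
|hA|\ \geq\ \left(1 - {(2K)^{C \log h} \over \sqrt{n}}\right) {n^h \over h!}.
$$
\end{theorem}

Every set of size $n$ has $|hA| \leq \binom{n+h-1}{h}$, so this determines
$|hA|$ asymptotically.

\begin{corollary} \label{main_cor}
There is an absolute constant $c > 0$ such that if $h \geq 2$, and $A$ is a
set of $n \geq h^{1/c}$ complex numbers with
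$$
|A.A|\ \leq\ n^{1 + c/\log h},
$$
then
$$
|hA|\ =\ \left(1 + O(n^{-1/4})\right) {n^h \over h!}.
$$
Moreover, for all $h \geq 2$, $n$ and $K$, the hypothesis $|A.A| \leq Kn$
implies
\begin{equation} \label{allK}
|hA|\ \geq\ n^h/(2K)^{O(h \log h)}.
\end{equation}
\end{corollary}

As far as we know, the asymptotic formula in this range is new even for sets
of integers. Our second theorem matches (\ref{bssz_bound}).

\begin{theorem} \label{main2}
There is an absolute constant $c > 0$ such that for all $k \geq 3$ and all
finite non-empty $A \subseteq \C$,
$$
\max(|kA|,|A^{(k)}|)\ \geq\ |A|^{c \log k/\log\log k}.
$$
\end{theorem}

\subsection{Some remarks}

The range $c/\log h$ in Corollary \ref{main_cor} and the exponent $h \log h$
in (\ref{allK}) are optimal up to constants, already over $\R$. This follows
from the construction in \cite{bssz}. In a totally real field of degree $d$,
let $U(Y)$ be the set of units all of whose conjugates have absolute value in
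$[e^{-Y},e^Y]$. By \cite[Section 3]{bssz} there are an absolute constant
$C_0$ and such fields of arbitrarily large degree in which
$$
C_0^{-d}\, Y^{d-1}\ \leq\ |U(Y)|\ \leq\ (C_0 Y)^{d-1} \qquad (Y \geq 1),
$$
and in which, for $Z \geq 1$, at most $(2Z+1)^d$ integers have all their
conjugates in $[-Z,Z]$. Take $h$ and $d$ large, $A = U(\sqrt h)$ and
$n = |A|$. Then $n \geq h^{d/3}$ and $A.A \subseteq U(2\sqrt h)$, so
$$
|A.A|\ \leq\ (2C_0^2)^d\, n\ \leq\ n^{1 + O(1/\log h)},
\qquad
|hA|\ \leq\ (3he^{\sqrt h})^d\ \leq\ n^{\sqrt h}.
$$
We do not determine the best constants, and these examples say nothing about
optimality for sets of integers.

Theorem \ref{main1} rests on a count of solutions to the equation
\begin{equation} \label{linear}
c_1 x_1 + \cdots + c_s x_s\ =\ 1,
\end{equation}
whose coefficients $c_i$ are non-zero. A solution is {\it non-degenerate} if
no non-empty subsum of the left-hand side vanishes.

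\begin{theorem} \label{count}
Let $A$ be a set of $n$ non-zero complex numbers with $|A.A| \leq Kn$. For
all integers $s \geq 2$ and $j \geq 1$, and all non-zero complex
$c_1,\dots,c_s$, the number of non-degenerate solutions to (\ref{linear}) in
$A^s$ is at most
$$
\left((2K)^{O(j \log s)}\, n^{1/j}\right)^{s-1}.
$$
\end{theorem}

The subspace theorem gives a bound independent of $n$, which Theorem
\ref{count} does not. In exchange, the dependence on $s$ is much better. Our
only deep input is the theorem from \cite{ggmt}.

The idea is to cut $A$ into cells that are small in the metric given by the
Weil height. If the solutions in one product of cells span an affine space of
dimension $d$, then $d+1$ of the cell centres are linear combinations of the
others, with coefficients of small height. Lemma \ref{independent} shows that
there are very few choices for such a centre. Each degree of freedom is
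therefore paid for either in choosing the cells or in choosing a point inside
them, but not in both.

Several ingredients have older sources. The use of heights, of a gap
principle, and of a separate treatment of very small solutions goes back to
work on unit equations \cite{bs,ess}. Lemma \ref{equi} is a form of Bilu's
equidistribution theorem \cite{bilu}, proved by the familiar discriminant
argument (compare \cite{frl}). The tree built in Lemma \ref{independent} is in
the spirit of metric Ramsey theory \cite{blmn}. The pigeonhole argument at the
end of the proof of Theorem \ref{main2} is from \cite{bc}.

\section{Preliminary lemmas and results} \label{prelim}

We begin with a reduction to algebraic numbers. If $\Sigma$ is a finite set of
non-zero complex numbers, the Nullstellensatz gives a ring homomorphism
$$
\varphi\ :\ \Q[\sigma,\sigma^{-1} : \sigma \in \Sigma]\ \to\ \Qbar,
$$
and $\varphi$ does not vanish on $\Sigma$. Given $A$ with $0 \notin A$, let
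$\Sigma$ contain the elements of $A$ and their non-zero differences. Then
$|\varphi(A)| = |A|$, and no sumset or product set of $\varphi(A)$ is larger
than the corresponding one for $A$. For Theorem \ref{count}, we also put in
$\Sigma$ the $c_i$ and all non-zero sums $\sum_{i \in I} c_i x_i$ with
$x_i \in A$. Then $\varphi$ maps non-degenerate solutions injectively to
non-degenerate solutions. So throughout this section all numbers are
algebraic.
\bigskip

We quote two results. The first is a case of the Pl\"unnecke-Ruzsa inequality
(see \cite{tv}).

\begin{theorem} \label{plunnecke}
If $S$ is a finite subset of an abelian group and $|S+S| \leq K|S|$, then
$|S+S+S| \leq K^3|S|$.
\end{theorem}

The second is \cite[Theorem 1.3]{ggmt}, which builds on \cite{gmt}.

\begin{theorem} \label{pfr}
If $S \subseteq \Z^d$ is finite and $|S+S| \leq K|S|$, then some subset
$S' \subseteq S$ with $|S'| \geq K^{-O(1)}|S|$ lies in an affine subspace of
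dimension $O(\log K)$.
\end{theorem}

Next we recall the Weil height (see \cite[Chapter 1]{bg}). Let $F$ be a number
field containing the numbers under discussion. For a place $v$ of $F$, let
$|\cdot|_v$ extend the usual archimedean or $p$-adic absolute value on $\Q$,
and put $w_v = [F_v:\Q_v]/[F:\Q]$. Then $\sum_{v | \infty} w_v = 1$, and the
product formula says that $\sum_v w_v \log|a|_v = 0$ for $a \neq 0$. For a
non-zero vector $x$, put
$$
\|x\|_v\ :=\ \max_i |x_i|_v, \qquad H(x)\ :=\ \sum_v w_v \log \|x\|_v.
$$
The height $H(x)$ is non-negative, independent of $F$, and unchanged when $x$
is multiplied by a non-zero scalar. The triangle inequality at each place
gives the following rule.

\begin{quote}
(H) \ Let $x^{(1)},\dots,x^{(k)}$ and $y$ be non-zero vectors. If each
coordinate of $y$ is a sum of at most $N$ terms of the form
$\pm x^{(1)}_{i_1} \cdots x^{(k)}_{i_k}$, then
$H(y) \leq H(x^{(1)}) + \cdots + H(x^{(k)}) + \log N$.
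\end{quote}

In particular, deleting coordinates does not increase the height. For non-zero
$a$ and $b$, define
$$
\rho(a,b)\ :=\ H(a,b)\ =\ {1 \over 2} \sum_v w_v
\bigl|\log|a|_v - \log|b|_v\bigr|.
$$
This is a pseudometric, invariant under dilations. All distances and diameters
below refer to $\rho$. A set is {\it $t$-separated} if its distinct elements
are at distance greater than $t$. By (H),
\begin{equation} \label{ratios}
H(1,a_1/b_1,\dots,a_k/b_k)\ \leq\ \rho(a_1,b_1) + \cdots + \rho(a_k,b_k).
\end{equation}

For the rest of the section we fix an integer $m \geq 2$ and a finite
non-empty set $X$ of non-zero algebraic numbers with $|X.X| \leq K|X|$. We
write
$$
Q\ :=\ (2K)^{\log_2 m}\ =\ m^{\log_2 (2K)}.
$$
Note that $2$, $K$ and $m$ are all at most $Q$.

\begin{lemma} \label{doubling}
There is a number $D$ with $2 \leq D \leq (2K)^{O(1)}$ such that, for every
$t > 0$, each subset of $X$ of diameter at most $2t$ can be split into at most
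$D$ sets of diameter at most $t$.
\end{lemma}

\pf Let $G$ be the multiplicative group generated by $X$, let
$\pi : G \to \Z^d$ be the quotient by its torsion subgroup, and put
$S = \pi(X)$. Let $P$ be a largest fibre of $\pi$ on $X$. By Theorem
\ref{plunnecke},
$$
|S+S|\,|P|\ \leq\ |X.X.P|\ \leq\ K^3|X|\ \leq\ K^3 |S|\,|P|.
$$
Theorem \ref{pfr} now gives $S' \subseteq S$, with $|S'| \geq K^{-O(1)}|S|$,
lying in a coset of a subspace $W \subseteq \R^d$ of dimension
$r = O(\log K)$. If $S$ meets $N$ cosets of $W$, then
$N|S'| \leq |S+S'| \leq K^3|S|$. Hence $N \leq K^{O(1)}$.

The map $a \mapsto ({1 \over 2} w_v \log|a|_v)_v$ is a homomorphism from $G$
to a finite-dimensional $\ell^1$ space, and it carries $\rho$ to the $\ell^1$
distance. It factors through $\pi$, so it maps $X$ into $N$ affine subspaces
of dimension at most $r$. In a normed space of dimension at most $r$,
comparing volumes shows that a ball of radius $2t$ is covered by $9^r$ balls
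of radius $t/2$. We may take $D = \max(2,9^rN)$.
\done

Thus $D^{O(\log m)} \leq Q^{O(1)}$. Let $V(t)$ be the largest size of a subset
of $X$ of diameter at most $t$. Then $V(2t) \leq DV(t)$.

\begin{lemma} \label{cells}
{\rm (a)} Let $0 < t \leq T$, and let $B \subseteq X$ have diameter at most
$T$. Then every $t/2$-separated subset of $B$ has at most $K^3D^3V(T)/V(t)$
elements. Hence $B$ is covered by this many sets of diameter at most $t$.

{\rm (b)} For each $L \geq 1$ there are scales $m = t_0 < t_1 < t_2 < \cdots$
such that, for all $i$,
$$
V(t_{i+1})\ \leq\ DL\,V(t_i), \qquad V(t_i)\ \geq\ \min(|X|,L^i).
$$
\end{lemma}

\pf (a) Let $S \subseteq B$ be $t/2$-separated. Let $P \subseteq X$ have
diameter at most $t/2$ and size $V(t/2) \geq V(t)/D$. Let $Z$ be a maximal
$2T$-separated subset of $X$. The balls of radius $2T$ about the points of $Z$
cover $X$, so $|X| \leq |Z| D^2 V(T)$.

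The products $spz$ with $(s,p,z) \in S \times P \times Z$ are distinct.
Indeed, if $spz = s'p'z'$ then $\rho(z,z') \leq T + t/2 \leq 2T$, so $z = z'$.
Then $\rho(s,s') = \rho(p,p') \leq t/2$, so $s = s'$ and $p = p'$. Therefore
$|S|\,|P|\,|Z| \leq K^3|X|$, which gives the bound on $|S|$. If $S$ is
maximal, the balls of radius $t/2$ about its points cover $B$.

(b) Let $t_{i+1}$ be the least of the numbers $2t_i, 4t_i, 8t_i, \dots$ with
$V(t_{i+1}) \geq \min(|X|,LV(t_i))$. Then $V(t_{i+1}/2) \leq LV(t_i)$, and
both claims follow.
\done

Call a finite set $Y$ of non-zero numbers {\it $\tau$-independent} if there is
no relation $\sum_{y \in Y} \alpha_y y = 0$ with $\alpha \neq 0$ and
$H(\alpha) \leq \tau$. Subsets of such a set are again $\tau$-independent. The
next lemma is the key one. It makes no assumption on the diameter of $E$.

\begin{lemma} \label{independent}
Let $t \geq m$ and $\tau = 4m^3t$. If $E \subseteq X$ is $t/2$-separated and
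has no $\tau$-independent subset of $m+1$ elements, then $|E| \leq Q^{O(1)}$.
\end{lemma}

\pf Let $E_0$ be a maximal $4\tau$-separated subset of $E$. By Lemma
\ref{doubling}, a ball of radius $4\tau$ contains at most $D^{O(\log m)}$
points of $E$. So it suffices to bound $|E_0|$.

For non-empty $Y \subseteq E_0$, write $H(Y)$ for the height of the vector
listing its elements. Call $Y$ {\it good} if it is $\tau$-independent and
$H(Y) \leq 2 \diam Y$. Singletons are good, and good sets have at most $m$
elements. We first show that distant good sets can be joined.

\begin{quote}
($*$) \ Let $Y$ and $Y'$ be good, with diameters at most $\sigma/8$, where
$\sigma = \rho(y,y') > 0$ for some $y \in Y$ and $y' \in Y'$. Then $Y$ and
$Y'$ are disjoint, and $Y \cup Y'$ is good.
\end{quote}

Disjointness follows from the triangle inequality. Let $u$ be the vector whose
coordinates are $z/y$ for $z \in Y$ and $z/y'$ for $z \in Y'$. Each of these
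two lists contains $1$, so (H) gives
$$
H(u)\ \leq\ H(Y) + H(Y')\ \leq\ \sigma/2,
\qquad
H(Y \cup Y')\ \leq\ H(u) + H(y,y')\ \leq\ 2\sigma.
$$
Now suppose that $\sum_{z \in Y \cup Y'} \alpha_z z = 0$, with $\alpha \neq 0$
and $H(\alpha) \leq \tau$. Put
$$
p\ =\ \sum_{z \in Y} \alpha_z z/y, \qquad
p'\ =\ \sum_{z \in Y'} \alpha_z z/y',
$$
so that $py + p'y' = 0$. As $Y$ and $Y'$ are $\tau$-independent, $p$ and $p'$
are not both zero. Hence $(p,p')$ is a non-zero multiple of $(y',-y)$, and (H)
gives
$$
\sigma\ =\ H(p,p')\ \leq\ \tau + \sigma/2 + \log m.
$$
Thus $\sigma \leq 4\tau$, contrary to the separation of $E_0$. This proves
($*$).
\bigskip

For non-empty $E' \subseteq E_0$, let $g(E')$ be the largest size of a good
subset of $E'$. Put $\kappa = \log_2(24D^6)$. We prove by induction on $|E'|$
that
\begin{equation} \label{tree}
|E'|\ \leq\ g(E')^\kappa.
\end{equation}
This will give $|E_0| \leq m^\kappa \leq Q^{O(1)}$, as required.

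Write $g = g(E')$. Among the good subsets of $E'$ with more than $g/2$
elements, let $Y_*$ have the least diameter, and fix $y_* \in Y_*$. The shells
$$
S_i\ :=\ \{y \in E'\ :\ 2^i \leq \rho(y,y_*) < 2^{i+1}\}, \qquad i \in \Z,
$$
partition $E' \setminus \{y_*\}$. Split each non-empty $S_i$ into at most
$D^6$ parts of diameter at most $2^{i-4}$. Let $Y_i$ be a largest good set
lying in a single part of $S_i$, and put $g_i = |Y_i|$. If $S_i$ is empty, put
$Y_i = \emptyset$ and $g_i = 0$.

We have $g_i \leq g/2$ for every $i$. Otherwise
$\diam Y_* \leq \diam Y_i \leq 2^{i-4}$, and by ($*$) the set $Y_* \cup Y_i$
would be good, with more than $g$ elements.

We also have $\sum_i g_i \leq 6g$. To see this, fix a residue class modulo
$6$, and join the non-empty $Y_i$ with $i$ in this class, in increasing order
of $i$. When we reach $Y_i$, the union of the earlier sets lies within
$2^{i-5}$ of $y_*$. It therefore has diameter at most $2^{i-4}$, and is at
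distance at least $2^{i-1}$ from $Y_i$. So ($*$) applies at each step, and the
whole union has at most $g$ elements.

If $g = 1$, then all $g_i$ vanish and $|E'| = 1$. If $g \geq 2$, we apply the
induction hypothesis to each part and get
$$
|E'|\ \leq\ 1 + D^6 \sum_i g_i^\kappa\ \leq\ 1 + 6D^6 g\,(g/2)^{\kappa-1}
\ =\ 1 + g^\kappa/2\ \leq\ g^\kappa.
$$
This proves (\ref{tree}).
\done

The next two lemmas deal with sets of small diameter.

\begin{lemma} \label{equi}
Let $N \geq 2$, and let $u = (u_1,\dots,u_N)$ have distinct coordinates. Then
$$
\sum_{v | \infty} w_v \left({|u_1 + \cdots + u_N|_v \over N\|u\|_v}\right)^2
\ \leq\ 2H(u) + {4 \over \sqrt N}.
$$
\end{lemma}

\pf Let $\theta = (1-1/N)^{1/2}$. Fix an archimedean place $v$, regard $F$ as
a subfield of $\C$ accordingly, and put $\xi_k = \theta u_k/\|u\|_v$. These
points lie in the unit disc, so
$|\xi_k - \xi_l| \leq |1 - \xi_k \overline{\xi_l}|$. Also
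$1 - |\xi_k|^2 \geq 1/N$, and
$$
\sum_{k,l} \log|1 - \xi_k \overline{\xi_l}|
\ =\ -\sum_{a \geq 1} {1 \over a} \Bigl|\sum_k \xi_k^a\Bigr|^2
\ \leq\ -\Bigl|\sum_k \xi_k\Bigr|^2.
$$
Removing the diagonal terms, we get
$$
\sum_{k \neq l} \log|\xi_k - \xi_l|\ \leq\
N \log N - \Bigl|\sum_k \xi_k\Bigr|^2.
$$
Since $N(N-1)\log(1/\theta) \leq N$ and $\theta^2 \geq 1/2$, it follows that
$$
\sum_{k \neq l} \log|u_k - u_l|_v\ \leq\ N(N-1)\log\|u\|_v + N(1 + \log N)
- {|u_1 + \cdots + u_N|_v^2 \over 2\|u\|_v^2}.
$$
At a non-archimedean place the left-hand side is at most
$N(N-1)\log\|u\|_v$. Sum over all places with the weights $w_v$. The left-hand
sides add up to $0$ by the product formula, and the lemma follows from
$1 + \log N \leq 2\sqrt N$.
\done

Let $\Lambda(t)$ be the least $\lambda \geq 1$ with the following property:
for all $1 \leq s \leq m$, all non-zero algebraic $c_1,\dots,c_s$, and all
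$B_1,\dots,B_s \subseteq X$ of diameter at most $t$, equation (\ref{linear})
has at most $\lambda^{s-1}$ non-degenerate solutions in
$B_1 \times \cdots \times B_s$. The case $s = 1$ holds trivially. The function
$\Lambda$ is non-decreasing and at most $|X|$.

\begin{lemma} \label{small}
We have $\Lambda(2m) \leq Q^{O(1)}$.
\end{lemma}

\pf Put $\eta = (2m)^{-13}$ and $N = (2m)^8$. A subset of $X$ of diameter at
most $2m$ splits into $Q^{O(1)}$ sets of diameter at most $\eta$, and
$s \leq 2(s-1)$ for $s \geq 2$. So it suffices to prove that
$\Lambda(\eta) \leq (2m)^{10}$.

Let $2 \leq s \leq m$, and let the $B_i$ have diameter at most $\eta$. To a
solution $x$ we attach the vector
$$
z\ =\ (z_0,z_1,\dots,z_s)\ =\ (-1,c_1x_1,\dots,c_sx_s),
$$
whose coordinates add up to $0$. Call a family of solutions {\it scattered}
if, for every pair $i \neq l$, the ratio $z_i/z_l$ takes distinct values on
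its members. We claim that a scattered family has fewer than $N$ members.

Suppose that $z^{(1)},\dots,z^{(N)}$ is scattered. For $i \neq l$ let $u^{il}$
be the vector with coordinates $u^{il}_k = z^{(k)}_i/z^{(k)}_l$. These are
within $2\eta$ of one another, so $H(u^{il}) \leq 2N\eta$ by (\ref{ratios}).
Put
$$
\sigma_{il}(v)\ =\ {|\sum_k u^{il}_k|_v \over N\|u^{il}\|_v},
\qquad
\phi_{il}(v)\ =\ \log {\|u^{il}\|_v \over |u^{il}_1|_v}\ \geq\ 0.
$$
By the product formula, $\sum_v w_v \phi_{il}(v) = H(u^{il})$.

Given an archimedean $v$, choose $l$ to maximize $|z^{(1)}_l|_v$. Since
$\sum_{i \neq l} \sum_k u^{il}_k = -N$, some $i \neq l$ has
$|\sum_k u^{il}_k|_v \geq N/m$. By the choice of $l$ we have
$\|u^{il}\|_v \leq e^{\phi_{il}(v)}$, so
$$
m^2 \sigma_{il}(v)^2\ \geq\ e^{-2\phi_{il}(v)}\ \geq\ 1 - 2\phi_{il}(v).
$$
Thus the sum of $m^2\sigma_{il}(v)^2 + 2\phi_{il}(v)$ over all ordered pairs
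$(i,l)$ is at least $1$ at every archimedean place. There are at most $2m^2$
pairs. Averaging over these places and using Lemma \ref{equi}, we obtain
$$
1\ \leq\ 2m^2\left(m^2\Bigl(4N\eta + {4 \over \sqrt N}\Bigr) + 4N\eta\right)
\ \leq\ 16m^4N\eta + {8m^4 \over \sqrt N}\ =\ {1 \over 2m} + {1 \over 2}.
$$
This is false, and the claim follows.

Now take a maximal scattered family of non-degenerate solutions. Every
non-degenerate solution shares some ratio with some member of the family. So
these solutions are covered by at most $Nm^2 \leq (2m)^{10}$ classes, on each
of which $z_i = \gamma z_l$ for some fixed $\gamma$ and $0 \leq l < i \leq s$.
Non-degeneracy forces $\gamma \neq -1$. Replace $z_i + z_l$ by
$(1+\gamma)z_l$, and divide the equation by $1+\gamma$ if $l = 0$. This maps
the class injectively to the non-degenerate solutions of an equation of the
form (\ref{linear}) in $s-1$ variables. By induction on $s$, there are at most
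$(2m)^{10(s-1)}$ non-degenerate solutions.
\done

The bound defining $\Lambda$ extends to affine subspaces, at a cost that
depends on their dimension.

\begin{lemma} \label{subspace}
Let $s \leq m$, let $B_1,\dots,B_s \subseteq X$ have diameter at most $t$, and
let $W$ be an affine subspace of dimension $d$ of the hyperplane
(\ref{linear}). Then $W$ contains at most $(3m\Lambda(t))^d$ non-degenerate
solutions from $B_1 \times \cdots \times B_s$.
\end{lemma}

\pf Write $\lambda = \Lambda(t)$ and $\mu = 3m\lambda$. We use induction on
$d$, the case $d = 0$ being trivial. Suppose that $d \geq 1$ and that $W$
contains a non-degenerate solution.

Regard the coordinates $x_i$ as functions on $W$, and let $G$ index those that
are not constant. Then $\sum_{i \in G} c_ix_i$ is constant on $W$, and this
constant is non-zero by non-degeneracy. So we may choose a minimal
$I \subseteq G$ for which there is an identity
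$$
\sum_{i \in I} c'_i x_i\ =\ 1 \quad {\rm on\ } W.
$$
We have $|I| \geq 2$. By minimality, the $c'_i$ are non-zero, the functions
$x_i$ with $i \in I$ are linearly independent, and no proper subfamily of them
has $1$ in its span. Consequently, fixing the coordinates in a proper subset
$I' \subset I$ lowers the dimension by $|I'|$, and fixing all those in $I$
lowers it by $|I|-1$.

For each point $x$ to be counted, choose a minimal $I' \subseteq I$ with
$\sum_{i \in I'} c'_ix_i = 1$. Then $(x_i)_{i \in I'}$ is a non-degenerate
solution of this equation, so for a given $I'$ there are at most
$\lambda^{|I'|-1}$ possibilities for it. There are at most $m^u$ subsets $I'$
of size $u$. By induction, the number of points is at most
$$
\sum_{u \geq 1} m^u \lambda^{u-1} \mu^{d-u}\ +\ \lambda^{|I|-1}\mu^{d-|I|+1}
\ \leq\ \left({1 \over 2} + {1 \over 3}\right)\mu^d\ \leq\ \mu^d.
$$
\done

We can now pass from one scale to a larger one.

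\begin{lemma} \label{recursion}
For $m \leq t \leq T$ we have
$$
\Lambda(T)\ \leq\ Q^{O(1)} \max\left(\Lambda(t),\ {V(T) \over V(t)}\right).
$$
\end{lemma}

\pf Let $2 \leq s \leq m$, and let $B_1,\dots,B_s \subseteq X$ have diameter
at most $T$. In each $B_i$ choose a maximal $t/2$-separated set of {\it
centres}. By Lemma \ref{cells}(a), each $B_i$ has at most
$$
M\ :=\ K^3D^3V(T)/V(t)
$$
centres. The {\it cell} of a centre consists of the points of $B_i$ within
$t/2$ of it. The cells cover $B_i$ and have diameter at most $t$.

Let $b = (b_1,\dots,b_s)$ be a tuple of centres, one from each $B_i$. Say that
$b$ has {\it type} $d$ if the product of its cells contains a non-degenerate
solution, and the non-degenerate solutions in this product span an affine
space of dimension $d$. Here $0 \leq d \leq s-1$. By Lemma \ref{subspace}, a
tuple of type $d$ accounts for at most $(3m\Lambda(t))^d$ solutions. We will
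show that the number of tuples of type $d$ is at most
\begin{equation} \label{types}
2^s M^{s-1-d}\, Q^{O(d+1)}.
\end{equation}
Multiplying these two bounds and summing over $d$, we find at most
$$
Q^{O(s)} \max(M,\Lambda(t))^{s-1}
$$
non-degenerate solutions in all. Since $s \leq 2(s-1)$, this gives the lemma.
\bigskip

Let $b$ have type $d$. Choose affinely independent solutions
$x^{(0)},\dots,x^{(d)}$ in the product of its cells. They lie on a hyperplane
that misses the origin, so they are linearly independent. Put
$y^{(u)}_i = x^{(u)}_i/b_i$. The vectors $y^{(u)}$ are then linearly
independent, $H(1,y^{(u)}) \leq mt$ by (\ref{ratios}), and
$$
\sum_{i=1}^s y^{(u)}_i\, c_ib_i\ =\ 1, \qquad u = 0,\dots,d.
$$
Choose a set $P$ of $d+1$ indices for which the matrix $(y^{(u)}_i)$, with
$i \in P$, is non-singular. Solving for the $c_ib_i$ with $i \in P$ by
Cramer's rule, we get for each such $i$ a representation
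\begin{equation} \label{representation}
c_ib_i\ =\ \beta_0 + \sum_{l \notin P} \beta_l\, c_lb_l,
\qquad H(1,\beta)\ \leq\ 2m^2t.
\end{equation}
Indeed, $(1,\beta)$ is proportional to a vector of signed maximal minors of
the matrix with rows $(1,y^{(u)})$. By (H), its height is at most
$m^2t + \log m! \leq 2m^2t$.

There are at most $2^sM^{s-1-d}$ choices for $P$ and the centres $b_l$ with
$l \notin P$. Fix them. For $i \in P$, let $E_i$ be the set of centres
$b_i \in B_i$ that have a representation (\ref{representation}).

Take any $m+1$ elements of $E_i$. Their vectors $\beta$ are non-zero and have
$s-d \leq m$ coordinates, so they are linearly dependent. Pass to a minimal
dependent subfamily, with $q \leq m+1$ members. The coefficients of its
dependence can be taken to be signed minors of order $q-1$. Apply (H) to the
$q$ vectors $(1,\beta)$, letting the vector omitted from a minor contribute
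its coordinate $1$. This shows that the coefficient vector has height at most
$$
2(m+1)m^2t + \log m!\ \leq\ 4m^3t.
$$
By (\ref{representation}), the same linear relation holds among the
corresponding elements of $E_i$. So $E_i$ has no $4m^3t$-independent subset of
$m+1$ elements. As $E_i$ is $t/2$-separated, Lemma \ref{independent} gives
$|E_i| \leq Q^{O(1)}$. This proves (\ref{types}).
\done

\section{Proof of Theorem \ref{main1}}

We first prove Theorem \ref{count}. By the reduction at the start of section
\ref{prelim}, we may assume that all the numbers are algebraic. Take $X = A$
and $m = s$, and let $t_0,t_1,\dots$ be the scales from Lemma \ref{cells}(b)
with $L = n^{1/j}$. Lemmas \ref{small} and \ref{recursion} give
$$
\Lambda(t_0)\ \leq\ Q^{O(1)}, \qquad
\Lambda(t_{i+1})\ \leq\ Q^{O(1)} \max(\Lambda(t_i),\ n^{1/j}).
$$
Hence $\Lambda(t_j) \leq Q^{O(j)}n^{1/j}$. Since $V(t_j) = n$, the whole set
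$A$ has diameter at most $t_j$. This proves Theorem \ref{count}.
\bigskip

We turn to Theorem \ref{main1}. It is trivial unless
$\sqrt n > (2K)^{C\log h}$, so we assume this, with $C$ large. We may also
assume that $0 \notin A$. Deleting $0$ at most doubles $K$ and multiplies
$n^h$ by at least $1 - h/n$, and both losses are absorbed by increasing $C$.

Call $a \in A^h$ {\it exceptional} if
$$
a_1 + \cdots + a_h\ =\ b_1 + \cdots + b_h
$$
for some $b \in A^h$ that is not a permutation of $a$. At most $h!$
unexceptional tuples can have the same sum. So it suffices to show that at
most $(2K)^{O(\log h)}n^{h-1/2}$ tuples are exceptional.

Given such $a$ and $b$, partition the $2h$ terms $a_i$ and $-b_i$ into minimal
vanishing subsums, which we call blocks. Each block has at least two terms.
Say that a block has shape $(u,u')$ if it contains $u$ of the $a_i$ and $u'$
of the $-b_i$. The values of $u$ add up to $h$, and so do those of $u'$. If
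every block with $u \geq u'$ had shape $(1,1)$, then all blocks would have
this shape, and $b$ would be a permutation of $a$. Therefore some block has
$u \geq u'$ and $u \geq 2$.

Fix the shape of this block and the positions of its $a_i$. Once one of these
$a_i$ is chosen, the other entries of the block form a non-degenerate solution
to an equation (\ref{linear}) in $u+u'-1 \leq 2u-1$ variables. By Theorem
\ref{count} with $j = 4$ (or trivially, if there is one variable), there are
at most $\lambda^{2u-2}$ such solutions, where
$$
\lambda\ =\ (2K)^{O(\log h)}\, n^{1/4}.
$$
The number of exceptional tuples is therefore at most
$$
\sum_{u=2}^h \binom{h}{u}(u+1)\, n\lambda^{2u-2}\, n^{h-u}
\ \leq\ n^h \sum_{u \geq 2} \left({4h^2\lambda^2 \over n}\right)^{u-1}
\ \leq\ 8h^2\lambda^2 n^{h-1}.
$$
In the last step we used $4h^2\lambda^2/n \leq 1/2$, which holds when $C$ is
large. This is the required bound, and Theorem \ref{main1} is proved.
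\bigskip

To deduce Corollary \ref{main_cor}, take $K = n^{c/\log h}$ and
$n \geq h^{1/c}$. For small $c$ we have
$(2K)^{C\log h} \leq n^{2Cc} \leq n^{1/4}$, which gives the lower bound in the
asymptotic formula. The upper bound follows from
$\binom{n+h-1}{h} \leq e^{h^2/n}n^h/h!$.

For (\ref{allK}), if $(2K)^{C\log h} \leq \sqrt n/2$ then Theorem \ref{main1}
gives $|hA| \geq n^h/h^h$. Otherwise $n^h \leq (2K)^{O(h\log h)}$, and there
is nothing to prove.

\section{Proof of Theorem \ref{main2}}

Here $A$ itself need not have few products, but it will lie in a set that
does. So we begin by proving the following estimate. If $X$ is a finite set of
non-zero algebraic numbers with $|X.X| \leq K|X|$, and $A \subseteq X$ is
non-empty, then for all $h \geq 2$,
\begin{equation} \label{subset}
|hA|\ \geq\ \left({|A| \over (2K)^{O(\log h)} \log(2|X|)}\right)^h.
\end{equation}

Take $m = 2h$, and let $t_0,t_1,\dots$ be the scales from Lemma
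\ref{cells}(b) with $L = 2$. Then $X$ has diameter at most $t_J$, where
$J = \lceil \log_2(2|X|) \rceil$. Put
$$
R\ :=\ {|A| \over Q^{C_1} J},
$$
where $C_1$ is a large absolute constant. For $a \in A$, let $i(a)$ be the
least $i$ such that at least $R$ elements of $A$ lie within $t_i$ of $a$. Thus
$0 \leq i(a) \leq J$.

Suppose first that $i(a) = 0$ for some $a$. Then some $B \subseteq A$ with
$|B| \geq R$ has diameter at most $2m$. We count the solutions to
$a_1 + \cdots + a_h = b_1 + \cdots + b_h$ in $B$ by splitting them into blocks,
as in the previous section. There are at most $m^m$ partitions of the terms,
each with at most $h$ blocks. A block with $q$ terms can be filled in at most
$|B|\Lambda(2m)^{q-2}$ ways. By Lemma \ref{small}, there are at most
$Q^{O(h)}|B|^h$ solutions. The Cauchy-Schwarz inequality gives
$|hA| \geq Q^{-O(h)}R^h$, which is (\ref{subset}).

Otherwise, there is an $i \geq 1$ for which
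$$
A'\ :=\ \{a \in A\ :\ i(a) = i\}
$$
has at least $|A|/J$ elements. Write $t = t_i$. A subset of $A'$ of diameter
at most $t_{i-1}$ has fewer than $R$ elements. Since
$V(t) \leq 2DV(t_{i-1})$, Lemma \ref{cells}(a) shows that a subset of $A'$ of
diameter at most $t$ has at most $Q^{O(1)}R$ elements. Hence a maximal
$t/2$-separated subset of $A'$ has at least $Q^{C_1 - O(1)}$ elements. If
$C_1$ is large, Lemma \ref{independent} shows that it contains a
$4m^3t$-independent set $\{b_1,\dots,b_h\}$.

Let $B_l$ be the set of elements of $A$ within $t$ of $b_l$, so that
$|B_l| \geq R$. We claim that the sums $a_1 + \cdots + a_h$ with $a_l \in B_l$
are distinct. If two different tuples $a$ and $a'$ had the same sum, then
$$
\sum_{l=1}^h \alpha_l b_l\ =\ 0, \qquad {\rm where}\quad
\alpha_l\ =\ a_l/b_l - a'_l/b_l.
$$
Here $\alpha \neq 0$, and $H(\alpha) \leq 2ht + \log 2 \leq 4m^3t$ by
(\ref{ratios}) and (H). This contradicts independence. So $|hA| \geq R^h$, and
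(\ref{subset}) holds in this case too.
\bigskip

Now let $A \subseteq \C$ have $n \geq 2$ elements, and put
$$
\omega\ :=\ c \log k/\log\log k,
$$
where $c > 0$ is small. Suppose, for a contradiction, that $|kA|$ and
$|A^{(k)}|$ are both less than $n^\omega$. Since $|kA| \geq n$, we have
$\omega > 1$, and for small $c$ this forces $k \geq 16$. Since $|kA| > k$, we
have $n^\omega > k$, and therefore
\begin{equation} \label{n_large}
2\ \leq\ \log k\ \leq\ n^c.
\end{equation}

Let $A_0 = A \setminus \{0\}$, so that $|A_0| \geq n^{1-c}$. By the reduction
in section \ref{prelim}, we may take $A_0$ to consist of algebraic numbers.
Put $\ell = \lfloor \log_2 k \rfloor$. The sets $A_0^{(2^i)}$, for
$0 \leq i \leq \ell$, all have between $1$ and $n^\omega$ elements. So one of
them, say $X$, satisfies
$$
|X.X|\ \leq\ K|X|, \qquad K\ :=\ n^{\omega/\ell}.
$$
This set contains a dilate of $A_0$, and we apply (\ref{subset}) to that
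dilate with $h = \lceil 2\omega \rceil$.

For small $c$ we have $h \leq \log k$. Using (\ref{n_large}) and
$\ell \geq (\log k)/2$, we find that
$$
(2K)^{\log h}\ \leq\ (\log k)\, n^{(\omega/\ell)\log\log k}\ \leq\ n^{3c}
$$
and
$$
\log(2|X|)\ \leq\ 2\omega \log n\ \leq\ 2(\log k)(c \log n)\ \leq\ n^{3c}.
$$
Therefore, if $c$ is small enough,
$$
|kA|\ \geq\ |hA_0|\ \geq\ n^{(1 - O(c))h}\ \geq\ n^{h/2}\ \geq\ n^\omega.
$$
This contradiction proves Theorem \ref{main2}.

\begin{thebibliography}{99}

\bibitem{av} F. Amoroso and E. Viada, {\it Small points on subvarieties of a
torus}, Duke Math. J. {\bf 150} (2009), 407--442.

\bibitem{blmn} Y. Bartal, N. Linial, M. Mendel and A. Naor, {\it On metric
Ramsey-type phenomena}, Ann. of Math. {\bf 162} (2005), 643--709.

\bibitem{bs} F. Beukers and H. P. Schlickewei, {\it The equation $x+y=1$ in
finitely generated groups}, Acta Arith. {\bf 78} (1996), 189--199.

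\bibitem{bilu} Yu. Bilu, {\it Limit distribution of small points on algebraic
tori}, Duke Math. J. {\bf 89} (1997), 465--476.

\bibitem{bssz} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, {\it The
sum-product conjecture is false for real numbers}, arXiv:2605.28781.

\bibitem{bg} E. Bombieri and W. Gubler, {\it Heights in Diophantine Geometry},
Cambridge University Press, 2006.

\bibitem{bc} J. Bourgain and M.-C. Chang, {\it On the size of $k$-fold sum and
product sets of integers}, J. Amer. Math. Soc. {\bf 17} (2004), 473--497.

\bibitem{bush} A. Bush and E. Croot, {\it Few products, many $h$-fold sums},
arXiv:1409.7349.

\bibitem{chang1} M.-C. Chang, {\it The Erd\H os-Szemer\'edi problem on sum set
and product set}, Ann. of Math. {\bf 157} (2003), 939--957.

\bibitem{chang2} M.-C. Chang, {\it Some consequences of the polynomial
Freiman-Ruzsa conjecture}, C. R. Math. Acad. Sci. Paris {\bf 347} (2009),
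583--588.

\bibitem{ch} E. Croot and D. Hart, {\it $k$-fold sums from a set with few
products}, arXiv preprint, April 2009.

\bibitem{es} P. Erd\H os and E. Szemer\'edi, {\it On sums and products of
integers}, in Studies in Pure Mathematics, Birkh\"auser, 1983, 213--218.

\bibitem{ess} J.-H. Evertse, H. P. Schlickewei and W. M. Schmidt, {\it Linear
equations in variables which lie in a multiplicative group}, Ann. of Math.
{\bf 155} (2002), 807--836.

\bibitem{frl} C. Favre and J. Rivera-Letelier, {\it \'Equidistribution
quantitative des points de petite hauteur sur la droite projective}, Math.
Ann. {\bf 335} (2006), 311--361.

\bibitem{ggmt} W. T. Gowers, B. Green, F. Manners and T. Tao, {\it On a
conjecture of Marton}, Ann. of Math. {\bf 201} (2025), 515--549;
arXiv:2311.05762.

\bibitem{gmt} B. Green, F. Manners and T. Tao, {\it Sumsets and entropy
revisited}, Random Structures Algorithms {\bf 66} (2025).

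\bibitem{hms} J. Harrison, A. Mudgal and H. Schmidt, {\it Uniform sum-product
phenomenon for algebraic groups and Bremner's conjecture}, arXiv:2603.06483.

\bibitem{konyagin} S. V. Konyagin, {\it $h$-fold sums from a set with few
products}, Mosc. J. Comb. Number Theory {\bf 4} (2014).

\bibitem{mudgal} A. Mudgal, {\it An Elekes-R\'onyai theorem for sets with few
products}, Int. Math. Res. Not. (2024); arXiv:2308.04191.

\bibitem{pz} D. P\'alv\"olgyi and D. Zhelezov, {\it Query complexity and the
polynomial Freiman-Ruzsa conjecture}, Adv. Math. {\bf 392} (2021);
arXiv:2003.04648.

\bibitem{tv} T. Tao and V. Vu, {\it Additive Combinatorics}, Cambridge
University Press, 2006.

\end{thebibliography}

\end{document}
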